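\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_2}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\sq}{\mathsf{s}}
\newcommand{\ff}{\boldsymbol{f}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ur}{\mathbf{1}_{\mathrm{ur}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\supp}{supp}

\title{Distribution of Extensions of Frattini Class Two\\ in Characteristic Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be any $2$-group of Frattini class two and order at least $16$. Over every global function field of characteristic $2$, we prove an asymptotic formula with power saving for the number of $G$-extensions of bounded discriminant. Its exponents are read off from finitely many explicit cones. The finiteness rests on an attainment theorem for log canonical thresholds, which we prove without resolution of singularities.
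\end{abstract}

\section{Main results}

Let $F$ be a global function field of characteristic $2$ with full constant field $\F_q$. For a finite group $G$ we study
$$Z(F,G;X)=\big|\{E/F:\Gal(E/F)\simeq G,\ \|\mathfrak d(E/F)\|\le X\}\big|,\qquad
\Phi(F,G;s)=\sum_{\Gal(E/F)\simeq G}\|\mathfrak d(E/F)\|^{-s},$$
where $\mathfrak d$ is the discriminant and $\|\mathfrak d\|=q^{\deg\mathfrak d}$. Throughout, $G$ is a nontrivial $2$-group of \emph{Frattini class at most two}, that is, its Frattini subgroup $Z$ is central and elementary abelian. Put $V=G/Z$, $|V|=2^n$ and $|Z|=2^z$. Squaring induces a quadratic map $\sq:V\to Z$, whose polar form is the commutator $[\,\cdot\,,\cdot\,]$. We impose no nondegeneracy condition on $\sq$.

A \emph{type} is a nonincreasing, left continuous family $N=(N_u)_{u>0}$ of subgroups of $G$ which is constant on $(0,2]$, has its jumps in $|G|^{-1}\ZZ$, is eventually trivial, and consists of normal subgroups of $N_2$. Let $V_u$ be the image of $N_u$ in $V$ and $Z_u=N_u\cap Z$. For $\lambda\in Z^\vee$ let $f(\lambda)$ be the largest $u$ with $\lambda(Z_u)\neq0$, or $0$ if there is none.

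Let $\cP$ be the space of polynomials in $t^{-1}$ with only odd exponents. We write $\deg$ for the pole order at $t=0$, with $\deg 0=-\infty$, and $y^{(2^j)}$ for the coordinatewise power of a vector. For $y\in V\otimes\cP$ put
\begin{equation}\label{h}
h_\lambda(y)=\max\Big\{\deg\lambda\sq(y),\ \ 2^{-j}\deg\lambda\big[y^{(2^j)},y\big]\quad(1\le j\le n+z)\Big\}.
\end{equation}
To a type we attach the affine cone over $\F_2$
$$Y(N)=\Big\{y=\sum\nolimits_{k\ge1}y_kt^{1-2k}\ :\ y_k\in V_{2k}\otimes\Fb,\quad h_\lambda(y)\le f(\lambda)-1\text{ for all }\lambda\in Z^\vee\Big\}$$
and the numbers
$$e(N)=\sum_{k\ge1}\dim Z_{2k},\qquad \dim N=\dim Y(N)+e(N),\qquad d(N)=\int_0^\infty\Big(|G|-\frac{|G|}{|N_u|}\Big)du.$$
Finally, let
$$a(G)=\sup_{N\neq1}\frac{1+\dim N}{d(N)}.$$
A type attaining the supremum is called \emph{dominant}. A \emph{dominant component} is a pair $(N,Y)$, where $N$ is dominant and $Y$ is a geometric component of $Y(N)$ of maximal dimension. Let $b(F,G)$ be the number of $\Gal(\Fb/\F_q)$-orbits of dominant components. For such an orbit $o$, let $d_o=d(N)$ and let $F_o$ be the constant extension of $F$ of degree $|o|$.

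\begin{theorem}\label{main1}
Let $G$ have Frattini class at most two, with $|G|\ge16$ or $G=Q_8$. Then the set of dominant types is finite and nonempty; in particular, $a(G)$ is rational. For some $\varepsilon>0$, the function
$$\Phi(F,G;s)\prod_o\zeta_{F_o}\big(1+d_o(s-a(G))\big)^{-1}$$
is holomorphic for $\Re(s)>a(G)-\varepsilon$, and it does not vanish at $s=a(G)$.
\end{theorem}

\begin{theorem}\label{main2}
Under the same assumptions, there is an $\varepsilon>0$ with
$$Z(F,G;q^m)=q^{a(G)m}P_m(m)+O\big(q^{(a(G)-\varepsilon)m}\big).$$
Here $P_m$ is a polynomial of degree $b(F,G)-1$ with positive leading coefficient, and it depends periodically on $m$. Thus
$$Z(F,G;X)\sim c\,X^{a(G)}\log(X)^{b(F,G)-1}$$
with $c>0$, as $\log_qX$ runs through any residue class modulo the period.
\end{theorem}

The proof has five parts. A \emph{Herbrand} formula shows that the local extensions of type $N$ lie over points of $Y(N)$. A substitution turns $Y(N)$ into a system of polynomial inequalities with constant coefficients, and a \emph{Jacobi} formula estimates its volume. This yields the finiteness assertion, by means of a theorem on the \emph{Cartier} operator which is proved in Appendix~A. Two \emph{Poisson} summations then express $\Phi(F,G;s)$ through \emph{Euler} products, and a \emph{Cauchy-Tauber} argument ends the proof.

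\section{Consequences and comparison with earlier work}

For $2$-groups outside characteristic $2$, Malle's conjecture \cite{Mal} predicts the exponent $2/|G|$. In characteristic $2$, the exponent of our groups has order of magnitude $\log|G|/|G|$.

\begin{prop}\label{bounds}
A type with $|N_2|=2^r>1$ satisfies
\begin{equation}\label{upper}
\frac{1+\dim N}{d(N)}\le\frac{r+1}{2(1-2^{-r})|G|}.
\end{equation}
We have
$$\frac{1+n+2z}{4|G|-2|V|-2}\le a(G)\le\frac{1+n+z}{2|G|-2},$$
and $a(G)>2/|G|$ holds for $|G|\ge16$.
\end{prop}
\begin{proof}
Let $2\le f_1\le\dots\le f_r$ be the jumps of $N$, a jump of index $2^k$ being listed $k$ times, and let $\bar f$ be their mean. Then $1+\dim N\le 1+r\bar f/2\le(r+1)\bar f/2$. Chebyshev's sum inequality gives $d(N)=|G|\sum_i2^{i-r-1}f_i\ge|G|(1-2^{-r})\bar f$. This proves (\ref{upper}), whose right side is nondecreasing in $r$.

For the lower bound take $N_u=G$ on $(0,2]$, $N_u=Z$ on $(2,4]$, and $N_u=1$ afterwards. Then $Y(N)$ contains every $y_1t^{-1}$, so $\dim N=n+2z$. The last assertion follows from $z+2^{2-z}\ge3$.
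\end{proof}

Wright \cite{Wri} counted abelian extensions by discriminant, except in the wild case. Lagemann \cite{Lag12,Lag15} counted abelian $p$-extensions in characteristic $p$ by conductor, and he conjectured a formula of the shape of Theorem~\ref{main2} for their discriminants. For $G=C_4^n$, the lower bound in Proposition~\ref{bounds} is his conjectured exponent. Potthast \cite{Pot} settled the elementary abelian case, where our two bounds coincide. Further results for abelian groups are due to Darda and Yasuda \cite{DY2}, Gundlach \cite{Gun} and He \cite{He}. Gundlach also points out an error in Section~4 of \cite{Lag15}; we use no result of that article.

For nonabelian $p$-groups, Gundlach and Seguin \cite{GS25,GS26} proved an exact local-global principle for the last ramification jump over $\F_q(T)$ in nilpotency class two. They derived asymptotics in that ordering for several families of groups, and showed that the exact principle fails for the discriminant. We know of no earlier global discriminant asymptotic for a nonabelian $p$-group in characteristic $p$. The class treated here is large: according to Li and Qiao \cite{LQ}, almost all finite groups, ordered by size, are $2$-groups of Frattini class two.

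An exponent of the form $\sup(1+\dim)/d$ was proposed by Darda and Yasuda \cite{DY1}. The main difficulty is that the supremum runs over infinitely many cones, cut out by an arbitrary system of quadrics and by Frobenius twists of their polar forms. It is not clear beforehand that it is attained. We reduce this question to the attainment of a log canonical threshold by a divisor, which in characteristic zero would follow from Hironaka's theorem.

We do not settle the problem for all $p$-groups. The reduction uses that a polynomial with odd exponents is $t$ times a square, and we have no substitute for this in odd characteristic or in higher class. The only nonabelian $2$-group of Frattini class two that we omit is the dihedral group of order $8$. We also have no closed formula for $a(G)$ in general.

\section{Notations and preliminaries}

We abbreviate $a=a(G)$. For a power $Q$ of $2$ let $K_Q=\F_Q((t))$, with valuation $-\deg$ and with the Haar measure giving $\F_Q[[t]]$ volume $1$. For a prime $\p$ of $F$ we write $Q=\|\p\|$, fix an identification $F_\p=K_Q$, and denote the absolute Galois group by $\Gamma_\p$.

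A homomorphism $\rho:\Gamma_\p\to G$ has the type $N_u=\rho(\Gamma_\p^{u-1})$, in the upper numbering, and its discriminant exponent is $d(\rho)=d(N)$ \cite[Chapter IV]{Ser}. We write $\rho\le N$ if the type of $\rho$ is termwise contained in $N$. The reduction of $\rho$ modulo $Z$ is $\bar\rho$, and $\ur$ is the indicator function of the unramified homomorphisms.

Let $U$ be a finite $\F_2$-vector space. A character $\chi:\Gamma_\p\to U$ is given by an Artin-Schreier equation $\theta^{(2)}-\theta=y_0+y$ with $y_0$ constant and a unique $y\in U\otimes\cP$, the \emph{polar part} of $\chi$. Put $U^*=\Hom(U,F^\times/F^{\times2})$. By Schmid's formula, the local symbol of $\chi$ and $f\in U^*$ is
$$\langle\chi,f\rangle_\p=(-1)^{\operatorname{Tr}\operatorname{Res}\,\langle y_0+y,\ \dlog f\rangle}.$$
It is trivial on all unramified $\chi$ if and only if $\p\notin\supp f$, where $\supp f$ is the set of primes at which some $f(u)$ has odd valuation. Only finitely many $f$ have empty support.

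Let $\varphi_\p$ be finitely supported functions on $\Hom(\Gamma_\p,U)$, almost all equal to $\ur$. Class field theory and Poisson summation give
\begin{equation}\label{poisson}
\sum_{\chi\in\Hom(\Gamma_F,U)}\prod_\p\varphi_\p(\chi_\p)=|U|\sum_{f\in U^*}\prod_\p\hat\varphi_\p(f),\qquad
\hat\varphi_\p(f)=\frac1{|U|}\sum_\chi\varphi_\p(\chi)\langle\chi,f\rangle_\p.
\end{equation}
This is the usual tool in the abelian case; compare \cite{Wri,DY2}. We apply it coefficientwise to power series in $q^{-s}$.

\section{Herbrand formula}

The next lemma is a counterpart in characteristic $2$ of Abrashkin's description of ramification \cite{Abr}, as used in \cite{GS25}. The dihedral case is due to Imai; see \cite{GS26}.

\begin{lemma}\label{jump}
Let $H$ be a central extension of $U$ by $\F_2$ with $|H|\le|G|$, and define $h$ by \textup{(\ref{h})} from its squaring map. Let $k$ be perfect, and let $\chi$ be a $U$-valued character of $k((t))$ with polar part $y$. Then the least last upper jump of a lift of $\chi$ to $H$ is $\max\{0,\deg y,h(y)\}$.
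\end{lemma}
\begin{proof}
Choose a bilinear form $\beta$ with $\beta(u,u)=\sq(u)$; it is a cocycle for $H$. The lifts of $\chi$ are given by
$$\theta^{(2)}-\theta=y_0+y,\qquad \zeta^2-\zeta=\beta(\theta,y_0+y)+c_0+c\qquad(c_0\in k,\ c\in\cP).$$
We show that the last jump is $\max\{m,\deg c,h(y)\}$, where $m=\max\{0,\deg y\}$. It is at least $m$, and we may assume that $k$ is algebraically closed.

Let $r>m$ be rational. The $r$-th ramification group acts trivially if and only if the torsor splits after pullback along $\iota:t\mapsto t(1+\tau)$ to the closed disc $|\tau|\le|t|^r$ over the completed algebraic closure of $k((t))$. This is the geometric form of Herbrand's theorem \cite[Section 3]{AS}.

On this disc, $\delta=\iota(y)-y$ has norm less than $1$. Put $\epsilon=\sum_{j\ge0}\delta^{(2^j)}$. The first equation then has the solution $\theta+\epsilon$ with $\theta$ constant, so it remains to examine the Artin-Schreier class of
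$$E=\beta(\theta+\epsilon,y_0+y+\delta)+\iota(c).$$
Constants and functions of norm less than $1$ have trivial class, and so has
$$\beta(\theta,\epsilon)^2+\beta(\theta,\epsilon)=\beta(\theta,\delta)+\beta(y_0+y,\epsilon+\delta).$$
Hence $E\equiv\iota(c)+\beta(\delta,y)+\sum_{j\ge1}[\delta^{(2^j)},y]$.

Since all exponents in $y$ are odd, we have $\delta=y\tau+O(\tau^2)$, and all coefficients of $\delta$ have degree at most $m$. The part $O(\tau^2)$ contributes only terms of norm less than $1$ to $E$. The same holds for $\iota(c)$ if $r\ge\deg c$. For such $r$ we obtain
$$E\equiv\Big(c+\sq(y)+\sum\nolimits_{j\ge1}\big[y^{(2^j)},y\big]^{2^{-j}}\Big)\tau,$$
where all large $j$ may be omitted, since the $j$-th term has degree at most $m(1+2^{-j})$.

The exponents in $c$ are odd integers, those in $\sq(y)$ are even integers, and those in the $j$-th term have exact denominator $2^j$. So there is no cancellation. Let $g$ be the supremum of the degrees of all these terms. The class of $E$ is trivial for $r>\max\{m,g\}$. If $g>m$, then for $r=g$ it is represented by a linear function of norm $1$, and is nontrivial. The last jump is therefore $\max\{m,g\}$. Its denominator divides $|H|$, so the terms with $j>n+z$ can be ignored.
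\end{proof}

Call a type \emph{regular} if $Z_u=Z$ holds whenever $u\le2$ or $V_u\neq0$.

\begin{prop}\label{lifts}
Let $\chi:\Gamma_\p\to V$ have polar part $y$, and let $N$ be a type.
\begin{enumerate}
\item[\textup{(a)}] If $\chi$ has a lift of type $N$, then $y\in Y(N)$. The lifts $\rho\le N$ of $\chi$ form either the empty set or a coset of the group of characters $\psi:\Gamma_\p\to Z$ with $\psi\le N$. This group has order $|Z|Q^{e(N)}$.
\item[\textup{(b)}] If $N$ is regular, then $\chi$ has a lift $\rho\le N$ if and only if $y\in Y(N)$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) The conditions $y_k\in V_{2k}\otimes\Fb$ and the order of the group come from Artin-Schreier theory. If $f(\lambda)=0$, then $\lambda\sq$ vanishes on $V_2$ and $h_\lambda(y)=-\infty$. Otherwise let $N'$ be the value of $N_u$ just to the right of $f(\lambda)$, so that $\lambda(N'\cap Z)=0$. The quotient of $N_2$ by $N'(Z_2\cap\ker\lambda)$ is a central extension by $\F_2$ whose squaring map is induced by $\lambda\sq$. Over $\Fb((t))$, the lift induces a homomorphism to this quotient with last jump at most $f(\lambda)-1$. Now apply Lemma~\ref{jump}.

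(b) A lift $\rho$ is the same as a family of lifts $\rho_\lambda$ to $G/\ker\lambda$, where $\lambda$ runs through a basis of $Z^\vee$ adapted to the flag $(Z_u)$. Suppose that $y_k\in V_{2k}\otimes\Fb$ for all $k$. By regularity, $\deg y\le f(\lambda)-1$, and $\rho\le N$ holds if and only if each $\rho_\lambda$ has last jump at most $f(\lambda)-1$. Apply Lemma~\ref{jump} again, and note that $h_{\lambda+\mu}\le\max\{h_\lambda,h_\mu\}$.
\end{proof}

\section{Jacobi formula}

We use the log discrepancy $A(\omega;w)$ defined at the start of Appendix~A.

\begin{lemma}\label{volume}
Let $\ff\subset R=\F_2[x_1,\dots,x_r]$ be a finite set containing $1,x_1,\dots,x_r$. Put $\delta(x)=\max_{f\in\ff}\deg f(x)$ for $x\in K_Q^r$, and $\delta(w)=-\min_{f\in\ff}w(f)$ for a semivaluation $w$. Then there is a number $\gamma>0$ with the following properties.
\begin{enumerate}
\item[\textup{(a)}] For each $\varepsilon>0$ we have $\vol\{x:\delta(x)\le m\}\ll_\varepsilon Q^{(\gamma+\varepsilon)m}$, uniformly in $Q$ and $m>0$.
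\item[\textup{(b)}] There is a $\ZZ$-valued valuation $w$ with $\delta(w)>0$ such that, for any integer $l\ge1$ and finitely many nonzero $g\in R$, the set of $x$ with $\deg g(x)=-lw(g)$ for all these $g$ has volume at least $Q^{\gamma l\delta(w)}/4$ for infinitely many $Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be the supremum of $-A(dx;w)/\delta(w)$ over all valuations with $\delta(w)>0$. By (\ref{lower}) we have $A(dx;w)\ge-r\delta(w)$, so $\gamma\le r$. The valuation given by the total degree shows $\gamma>0$.

Apply Theorem~\ref{attain} over $K=\F_2(\pi)$, with $v(\pi)=1$, to the function
$$A(\dlog\pi\wedge dx;w)+(r+1)\max\{0,\delta(w)-1\}.$$
Its first term is at least $A(dx;w|_{\F_2(x)})$, with equality for Gauss extensions. So its infimum is $-\gamma$, and a minimiser has $\delta(w)=1$. The restriction of a divisorial minimiser to $\F_2(x)$ is divisorial, by Abhyankar's inequality. Rescaling it, we obtain a divisorial $w$ with value group $\ZZ$ and $-A(dx;w)=\gamma\delta(w)>0$.

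(b) Choose a smooth affine model on which $w$ is the order along a smooth prime divisor $D=\{\pi=0\}$ whose complement is open in affine space. After shrinking the model, each $g$ is $\pi^{w(g)}$ times a unit, and $dx$ is $\pi^{A(dx;w)-1}$ times a generator of the canonical sheaf. By change of variables, the integral points at which $\pi$ has valuation $l$ fill a set of volume
$$(1-Q^{-1})\,|D(\F_Q)|\,Q^{1-r-lA(dx;w)}.$$
The Lang-Weil estimate gives $|D(\F_Q)|\ge Q^{r-1}/2$ for infinitely many $Q$.

(a) For $g=(g_1,\dots,g_r)\in R^r$ let $J(g)$ be the Jacobian determinant. We claim that every semivaluation $w$ on $R$ with $\delta(w)\le1$ admits a $g$ with $w(J(g))<\infty$ and
\begin{equation}\label{jac}
\sum\nolimits_iw(g_i)-w(J(g))>-\gamma-\varepsilon.
\end{equation}
If $w$ has a kernel, let $g_1$ be a nonzero element of least degree in it. It is not a square, so one of its partial derivatives lies outside the kernel. Complete $g_1$ by coordinate functions.

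Otherwise let $A'$ be the supremum of the left side of (\ref{jac}). We may assume that it is finite. Choose $g$ attaining it up to $\eta>0$. By Cramer's rule, the derivations $\partial_i=g_i\,\partial/\partial g_i$ satisfy $w(\partial_ih)\ge w(h)-\eta$ for all $h$. The Cartier operator $C$ of $\dlog g_1\wedge\dots\wedge\dlog g_r$ is given by $C(h)^2=\prod_i(1-\partial_i)h$, so this form has log discrepancy at most $r\eta$. Hence $-\gamma\le A(dx;w)\le A'+r\eta$, which proves the claim.

The semivaluations with $\delta\le1$ form a compact space under pointwise convergence. It is therefore covered by finitely many sets $\{w(g_i)>b_i,\ w(J(g))<b\}$ with $\sum b_i-b>-\gamma-\varepsilon$. A point $x$ with $\delta(x)\le m$ defines the semivaluation $h\mapsto-\deg h(x)/m$ in this space. Where $J(g)\neq0$, the fibres of $g$ have bounded size. By change of variables, the points $x$ belonging to one of these sets thus have volume $O(Q^{(b-\sum b_i)m})$.
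\end{proof}

\begin{prop}\label{finite}
There is a number $\alpha<a$ such that, for every $\varepsilon>0$,
$$|Y(N)(\F_Q)|\,Q^{e(N)}\ll_\varepsilon Q^{(\alpha+\varepsilon)(d(N)+|G|)}$$
holds uniformly in $N$ and $Q$. The set of dominant types is finite and nonempty.
\end{prop}
\begin{proof}
A \emph{flag} is a chain $I_1\supset\dots\supset I_{r+1}=1$ of normal subgroups of a subgroup $I_1\le G$, with steps of index $2$. Every nontrivial type arises from a flag and numbers $f_0=0$ and $2\le f_1\le\dots\le f_r$, by setting $N_u=I_k$ on $(f_{k-1},f_k]$. Then $d(N)=\sum_k(G:I_k)f_k$.

Fix a flag, and let $\bar I_k$ be the image of $I_k$ in $V$. Choose coordinates $x_1,\dots,x_r$ on $\bar I_1\oplus(I_1\cap Z)$, each defined on one summand, such that $x_k$ vanishes on $\bar I_{k+1}\oplus(I_{k+1}\cap Z)$. Suppose that $x_k=\lambda$ is a central coordinate. It kills $[I_1,I_{k+1}]$ and the squares of $I_{k+1}$. So the polynomials
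$$P_{k,0}=\lambda\sq(x),\qquad P_{k,j}=\lambda\big[x^{(2^j)},x\big]\quad(1\le j\le n+z)$$
involve only $x_1,\dots,x_{k-1}$. For $x\in K_Q^r$ define
$$g_k(x)=\max\big\{0,\ \deg x_i,\ 2^{-j}\deg P_{i,j}(x):i\le k\big\},\qquad D(x)=2\sum\nolimits_k(G:I_k)g_k(x).$$
These functions are invariant under translation by $\F_Q[[t]]^r$. Moreover, $2^{n+z}D$ is a function $\delta$ as in Lemma~\ref{volume}, for a set $\ff$ of monomials in the $x_i$ and $P_{i,j}$. Let $\alpha$ be the maximum of $2^{n+z}\gamma$ over all flags.

The quantity to be estimated counts the pairs $(y,c)$ with $y\in Y(N)(\F_Q)$ and $c=\sum c_kt^{1-2k}$, where $c_k\in Z_{2k}\otimes\F_Q$. We substitute
$$(y,c)=t\,x^{(2)},\qquad x\in\big(t^{-1}\F_Q[t^{-1}]\big)^r.$$
Then $\lambda\sq(y)=t^2P_{k,0}(x)^2$ and $\lambda[y^{(2^j)},y]=t^{2^j+1}P_{k,j}(x)^2$. Consequently, for $(y,c)$ to be counted it is necessary that $2g_k(x)\le f_k+1$ for all $k$, and it is sufficient that $2g_k(x)\le f_k$ for all $k$. The necessary condition bounds the count by $\vol\{D\le d(N)+|G|\}$, and Lemma~\ref{volume}(a) gives the estimate.

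Next take a flag attaining $\alpha$, and apply Lemma~\ref{volume}(b) with $l=2^{n+z}$. We obtain a set on which the $g_k$ are constant integers, not all zero, and whose volume is at least $Q^{\alpha D}/4$. Put $f_k=2g_k$ and discard the initial steps of the flag with $f_k=0$. By the sufficient condition, the resulting type has $\dim N\ge\alpha\,d(N)$. Hence $a>\alpha$.

Finally, every type satisfies $\dim N\le\alpha(d(N)+|G|)$. So only finitely many types have $(1+\dim N)/d(N)>(a+\alpha)/2$.
\end{proof}

From now on we assume $|G|\ge16$ or $G=Q_8$.

\begin{prop}\label{regular}
Every dominant type $N$ is regular.
\end{prop}
\begin{proof}
The space $V_u$ is constant on each interval $(2k-2,2k]$. Otherwise we could intersect $N_u$ there with the preimage of $V_{2k}$, which lowers $d(N)$ and preserves $\dim N$. Let $M$ be the largest even integer with $V_M\neq0$, or $M=2$ if there is none. Suppose that there is a $g\in Z\setminus Z_M$, and put
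$$\vartheta=\int_{M-2}^M\frac{|G|}{|N_u|}\,du.$$
Let $u_0\le M$ be the least positive even integer with $g\notin Z_{u_0}$. Adjoining $g$ to $N_u$ for all $u\le u_0$ raises $\dim N$ by at least $1$, and $d(N)$ by at most $\vartheta/2$. By dominance, $a\vartheta\ge2$.

If $M=2$, this says $|N_2|\le a|G|$. Then (\ref{upper}) forces $|N_2|=a|G|=2$. This is impossible for $|G|\ge16$. For $G=Q_8$ it gives $N_2=Z$, again a contradiction.

If $M\ge4$, put $k=\dim V_M$ and replace $N_u$ by $Z_u$ for $u>M-2$. This lowers $d(N)$ by $(2^k-1)\vartheta$. It cuts the cone $Y(N)$ by $k$ linear equations, so it lowers $\dim N$ by at most $k$. By dominance, $k\ge(2^k-1)a\vartheta\ge2(2^k-1)$, which is absurd.
\end{proof}

\section{Poisson formula}

Below, $\varepsilon>0$ is small in terms of $G$, and all estimates are uniform for $\Re(s)\ge a-\varepsilon$. Define $R_\p(\rho)$ by
\begin{equation}\label{split}
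Q^{-sd(\rho)}=\ur(\rho)+\sum_{N\text{ dominant}}Q^{-sd(N)}\mathbf 1_{\rho\le N}+R_\p(\rho).
\end{equation}

\begin{lemma}\label{rem}
We have $\sum_\rho|R_\p(\rho)|\ll Q^{-1-\varepsilon}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{lifts}(a), at most $|G|\,|Y(N)(\F_Q)|\,Q^{e(N)}$ homomorphisms have type $N$. The number of types with $d(N)\le d$ is polynomially bounded in $d$. By Proposition~\ref{finite}, the types with $d(N)$ beyond a suitable constant contribute $O(Q^{-2})$ in total. Each of the finitely many remaining nontrivial, nondominant types has $\dim N-a\,d(N)<-1$.

It remains to consider those $\rho\le N$ whose type $N'$ is strictly smaller than the dominant type $N$. If $N'\neq1$, then $\dim N'\le a\,d(N')-1<\dim N$. If $N'=1$, then $\dim N'<\dim N$ holds as well, since a central subgroup of order $2$ shows $a\ge2/|G|$, and $d(N)\ge|G|$. These $\rho$ contribute $O(Q^{-2+\varepsilon d(N)})$.
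\end{proof}

Fix a subspace $U\subseteq V$, a character $\chi_0:\Gamma_F\to V$, and a finite set $S$ of primes containing those which ramify in $\chi_0$. Let $\mathcal X$ be the set of $\chi\in\Hom(\Gamma_F,U)$ with $\chi_\p=0$ for all $\p\in S$. Put
$$\Phi_{U,\chi_0,S}(s)=\sum_{\substack{\rho:\Gamma_F\to G\\ \bar\rho\in\chi_0+\mathcal X}}\prod_\p Q^{-sd(\rho_\p)},\qquad
W_\p(\chi)=\frac1{|Z|}\sum_{\substack{\rho:\Gamma_\p\to G\\ \bar\rho=\chi}}Q^{-sd(\rho)}.$$

\begin{prop}\label{first}
The difference $\Phi_{U,\chi_0,S}(s)-|Z|\sum_{\chi\in\mathcal X}\prod_\p W_\p(\chi_{0,\p}+\chi_\p)$ is holomorphic for $\Re(s)>a-\varepsilon$.
\end{prop}
\begin{proof}
Since $H^2(\Gamma_F,Z)=0$, each $\bar\rho=\chi_0+\chi$ has a lift $\rho_0$. Apply (\ref{poisson}) for the group $Z$ to $\varphi_\p(\psi)=Q^{-sd(\rho_0\psi)}$. These functions are invariant under unramified twists, so only the finitely many $f\in Z^*$ with empty support contribute. The term $f=1$ is the one displayed.

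For $f\neq1$ we have $\dlog f\neq0$. Hence, for all $\p$ outside a finite set depending only on $f$, the symbol $\langle\,\cdot\,,f\rangle_\p$ is nontrivial on the characters of conductor exponent at most $2$. By Propositions~\ref{lifts}(a) and~\ref{regular}, the dominant terms in (\ref{split}) then cancel in $\hat\varphi_\p(f)$. Thus
$$|\hat\varphi_\p(f)|\le\ur(\bar\rho_\p)+\sum_{\rho\text{ lifting }\bar\rho_\p}|R_\p(\rho)|.$$
A global character is determined by its polar parts up to a bounded number of choices. By Lemma~\ref{rem}, the sum of $\prod_\p|\hat\varphi_\p(f)|$ over all $\chi$ is therefore $\ll\prod_\p(1+O(Q^{-1-\varepsilon}))<\infty$. The finitely many omitted primes contribute bounded factors, by (\ref{split}).
\end{proof}

\section{Euler formula}

For a subspace $U'\subseteq V$, let $\Lambda_{U'}(s)$ be the product of the functions $\zeta_{F_o}(1+d_o(s-a))$ over the orbits of dominant components contained in $U'\otimes\cP$. It has no zeros for $\Re(s)>a-\varepsilon$, by the theorem of Hasse-Weil.

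\begin{prop}\label{euler}
There are functions $H$ and $H_{U'}$, holomorphic for $\Re(s)>a-\varepsilon$, with $H_U(a)>0$ and
$$\Phi_{U,\chi_0,S}(s)=H(s)+\sum_{U'\subseteq U}H_{U'}(s)\Lambda_{U'}(s).$$
\end{prop}
\begin{proof}
Apply (\ref{poisson}) to $\varphi_\p(\chi)=W_\p(\chi_{0,\p}+\chi)$, multiplied by $\mathbf 1_{\chi=0}$ for $\p\in S$. Let $\p\notin S$, and let $y$ be the polar part of $\chi$. By Propositions~\ref{lifts} and~\ref{regular},
$$\varphi_\p(\chi)=\ur(\chi)+\sum_{N\text{ dominant}}Q^{e(N)-sd(N)}\mathbf 1_{y\in Y(N)}+r_\p(\chi),\qquad\sum_\chi|r_\p(\chi)|\ll Q^{-1-\varepsilon}.$$
The main terms depend only on $y$. Hence $\hat\varphi_\p(f)\ll Q^{-1-\varepsilon}$ for $\p\in\supp f$.

For $\p\notin\supp f$, consider the linear form $\ell(y)=\operatorname{Res}\langle y,\dlog f\rangle$ on the cone $Y'=Y(N)\cap(U\otimes\cP)$. Summing over lines gives
$$\sum_{y\in Y'(\F_Q)}(-1)^{\operatorname{Tr}\ell(y)}=\big|(Y'\cap\ker\ell)(\F_Q)\big|+O\big(Q^{\dim Y(N)-1}\big).$$
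The Lang-Weil estimate now yields, uniformly in $f$,
\begin{equation}\label{factor}
\hat\varphi_\p(f)=1+\sum_{(N,Y)}Q^{-1-d(N)(s-a)}+O(Q^{-1-\varepsilon}).
\end{equation}
The sum runs over the dominant components which are defined over $\F_Q$, lie in $U\otimes\cP$, and satisfy $\ell|_Y=0$.

If $Y\subseteq(\ker f)\otimes\cP$, then $\ell|_Y=0$ for all these primes. Suppose instead that $Y\not\subseteq(\ker f)\otimes\cP$. The cone $Y(N)$ is stable under the substitutions $t\mapsto\mu t$. As $N$ is regular, it is also stable under passing from $y$ to the polar part of $(1+\mu t^2)y$. Both families are irreducible and contain the identity, so they preserve $Y$. The linear span of $Y$ therefore contains a vector $ut^{-1}$ with $u\notin(\ker f)\otimes\Fb$.

Logarithmic differentials are fixed by the Cartier operator, so their independence over $\F_2$ implies independence over $\Fb$. Hence the differential $\langle u,\dlog f\rangle$ is nonzero. Its poles are simple and lie over $\supp f$. If $\ell|_Y=0$, then it vanishes at a point over $\p$. So this happens only for a set $S_f$ of primes of total degree $O(1+\deg\supp f)$.

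Divide each $\hat\varphi_\p(f)$ by the Euler factor of $\Lambda_{\ker f}$ at $\p$. The quotient is $O(1)$ for $\p\in S\cup S_f$ and $O(Q^{-1-\varepsilon})$ for $\p\in\supp f\setminus S$. By (\ref{factor}), it is $1+O(Q^{-1-\varepsilon})$ for all other primes. A set of primes of total degree $m$ has $o(m)$ elements. Therefore
$$\prod_\p\hat\varphi_\p(f)=H_f(s)\Lambda_{\ker f}(s),\qquad H_f(s)\ll q^{-(1+\varepsilon/2)\deg\supp f},$$
with $H_f$ holomorphic. There are $O(|U|^{|T|})$ elements $f$ with a given support $T$, so $\sum_fH_f$ converges absolutely and uniformly.

Group the terms by $\ker f$ and use Proposition~\ref{first}. Only $f=1$ has kernel $U$, and $H_1(a)$ is an absolutely convergent product of positive numbers.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main1}}]
The first assertion is Proposition~\ref{finite}. Since $Z$ is the Frattini subgroup, $\rho$ is surjective if and only if $\bar\rho$ is. M\"obius inversion gives
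$$|\Aut(G)|\,\Phi(F,G;s)=\sum_{U\subseteq V}\mu(V/U)\,\Phi_{U,0,\emptyset}(s).$$
So $\Phi(F,G;s)/\Lambda_V(s)$ is holomorphic, by Proposition~\ref{euler}.

Now let $U$ be the least subspace such that $U\otimes\cP$ contains all dominant components. Choose a surjective $\chi_0$, and let $S$ be so large that the groups $\chi_0(\Gamma_\p)$ with $\p\in S$ generate $V$. Then $\Phi_{U,\chi_0,S}$ counts only surjections. At $s=a$, the function $\Lambda_U$ has a pole of order $b(F,G)$, and each $\Lambda_{U'}$ with $U'\subsetneq U$ has smaller pole order. Since $H_U(a)>0$, the series $\Phi_{U,\chi_0,S}$ has a pole of order $b(F,G)$ there. It is a subseries of $|\Aut(G)|\Phi(F,G;s)$, which proves the nonvanishing.
\end{proof}

\section{Cauchy-Tauber formula}

\begin{proof}[\textbf{Proof of Theorem \ref{main2}}]
With $T=q^{-s}$ we have $\sum_mZ(F,G;q^m)T^m=\Phi(F,G;s)/(1-T)$. By Theorem~\ref{main1}, this function is meromorphic on a disc of radius greater than $q^{-a}$. Its poles there are products of $q^{-a}$ with roots of unity. Their order is at most $b(F,G)$, with equality at $T=q^{-a}$.

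Cauchy's formula gives the expansion, with periodic polynomials $P_m$. The coefficient $c(m)$ of degree $b(F,G)-1$ is nonnegative and has nonzero mean. Since $Z(F,G;X)$ is nondecreasing, we have $c(m+1)\ge q^{-a}c(m)$. Hence $c(m)>0$ for all $m$.
\end{proof}

\appendix
\section{Cartier formula}

The notation of this appendix is independent of the rest. Here $p$ is any prime, and fields other than completions and algebraic closures are finitely generated over $\F_p$. Valuations are real valued, and semivaluations may take the value $\infty$. A valuation is \emph{divisorial} if its value group is infinite cyclic and its residue field has transcendence degree one less than the field.

A nonzero top form $\omega$ on a field $F$ has a Cartier operator $C=C_\omega:F\to F$. If $\omega=\dlog y_1\wedge\dots\wedge\dlog y_k$ for a $p$-basis $y$, then $C(\sum_{0\le i_j<p}g_i^py^i)=g_0$. In general, $C_{h\omega}(g)=C_\omega(hg)/h$. The \emph{log discrepancy} $A(\omega;w)$ is the least $a\le\infty$ with
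\begin{equation}\label{cart}
p\,w(Cg)\ge w(g)-(p-1)a\qquad\text{for all }g.
\end{equation}
Such a definition appears in \cite{Can}; the supremum in the proof of Lemma~\ref{volume}(a) is the one behind Temkin's K\"ahler seminorm \cite{Tem}.

We have $A(h\omega;w)=A(\omega;w)+w(h)$. For divisorial $w$, a uniformiser $\pi$ and lifts $y$ of a separating transcendence basis of the residue field form a $p$-basis with orthogonal monomials. So $\omega_w=\dlog\pi\wedge\dlog y$ has log discrepancy $0$, and every $A(\omega;w)$ lies in the value group.

Now let $F=K(x_1,\dots,x_n)$ and $\omega=\omega_K\wedge dx$. Then $C$ preserves $K[x]$ and satisfies $\deg Cg\le(\deg g)/p$ for the total degree. No nonzero proper ideal of $K[x]$, or of a localisation, is stable under $C$. Since $C(c\prod x_i^{p-1})=C_{\omega_K}(c)$ for $c\in K$, we have
\begin{equation}\label{lower}
A(\omega;w)\ge A(\omega_K;w|_K)+\sum\nolimits_iw(x_i).
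\end{equation}

\begin{theorem}\label{attain}
Let $v$ be a divisorial valuation on $K$, and let $L>n$ be an integer. Let $\ff\subset K[x]$ be a finite set of nonzero polynomials containing $1$ and a scalar multiple of each $x_i$. Then, on the set of valuations of $F$ extending $v$, the function
$$\Psi(w)=A(\omega;w)-L\min_{f\in\ff}w(f)$$
attains its minimum at a divisorial valuation.
\end{theorem}

We need three lemmas. The first combines the usual construction of multiplicative seminorms \cite[Chapter 1]{Ber} with the conductor argument for Frobenius splittings \cite[Section 1.2]{BK}. The second uses test elements in the manner of \cite{HH}.

\begin{lemma}\label{perron}
Let $S\subseteq F$ be a $C$-stable ring. Let $\nu:S\to\RR\cup\{\infty\}$ satisfy \textup{(\ref{cart})} and
$$\nu(0)=\infty,\quad\nu(1)=0,\quad\nu(g+h)\ge\min\{\nu(g),\nu(h)\},\quad\nu(gh)\ge\nu(g)+\nu(h).$$
Put $\bar\nu(g)=\lim\nu(g^k)/k$, and let $\bar\nu(h)<\infty$. Then there is a semivaluation $w\ge\nu$ on $S$ with $w(h)=\bar\nu(h)$ which satisfies \textup{(\ref{cart})} with the same $a$.
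\end{lemma}
\begin{proof}
The function $\bar\nu$ has the displayed properties, and $\bar\nu(g^k)=k\bar\nu(g)$. We check (\ref{cart}) for it. Let $\lambda<\bar\nu(g)$ and put $\mu(x)=\inf_{j\ge0}(\nu(xg^j)-j\lambda)$. Then $\mu\le\nu$ and $\mu(1)>-\infty$, and $\mu$ satisfies (\ref{cart}). Moreover, $\mu(gx^p)\ge\lambda+p\mu(x)$. From $xC(g)=C(gx^p)$ we get
$$\mu(xC(g))\ge\mu(x)+(\lambda-(p-1)a)/p.$$
Iteration yields $p\bar\nu(Cg)\ge\lambda-(p-1)a$, as required.

We may thus assume $\nu=\bar\nu$. If $\nu(g)<\infty$, then
$$\nu_g(x)=\lim_k\big(\nu(xg^k)-k\nu(g)\big)\ge\nu(x)$$
has all the same properties, and $\nu_g(xg)=\nu_g(x)+\nu(g)$. Consider the functions $\nu'\ge\nu_h$ which have these properties and satisfy $\nu'(xh)=\nu'(x)+\nu(h)$. By Zorn's lemma there is a maximal one, $w$. Maximality gives $w_g=w$ whenever $w(g)<\infty$, so $w$ is a semivaluation.
\end{proof}

Let $E/E_0$ have transcendence degree $n$, and fix a Cartier operator $C$ on $E$. A \emph{degree function of cost} $\kappa>0$ consists of a $C$-stable $E_0$-algebra $S$ with fraction field $E$ and a function $\deg:S\to[0,\infty)$ which vanishes on $E_0$ and satisfies
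$$\deg(g+h)\le\max\{\deg g,\deg h\},\quad\deg gh\le\deg g+\deg h,\quad p\deg Cg\le\deg g+(p-1)\kappa.$$
Its \emph{volume} is $\liminf_kk^{-n}\dim_{E_0}\{g:\deg g\le k\}$. Let $\Xi$ be the set of valuations $\xi$ on $E$ of log discrepancy at most $\kappa$ with $\xi\ge-\deg$ on $S$. Put
$$\deg^*g=\sup\big(\{0\}\cup\{-\xi(g):\xi\in\Xi\}\big).$$
This is again a degree function of cost $\kappa$, and $\deg^*\le\deg$. Every $\xi\in\Xi$ is trivial on $E_0$.

\begin{lemma}\label{star}
The functions $\deg$ and $\deg^*$ have the same volume.
\end{lemma}
\begin{proof}
It suffices to find $c\neq0$ with $\deg cg\le\deg^*g+O(1)$. Put $\overline{\deg}\,g=\lim(\deg g^k)/k$.

Choose a finitely generated subring $S'\subseteq S$ with fraction field $E$, and $0\neq c_1\in S'$ such that $S'[1/c_1]$ is smooth and the form defining $C$ generates its canonical module. Regular rings are strongly $F$-regular \cite{HH}. So for $0\neq g\in S'$ there are $h\in S'$ and $e,j$ with $C^e(hg)=c_1^j$. Hence every nonzero $C$-stable prime of $S$ contains $c_1$.

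Apply Lemma~\ref{perron} to $-\deg$ and the element $c_1g$, for $0\neq g\in S$. The kernel of the resulting semivaluation is $C$-stable and avoids $c_1$, so the semivaluation lies in $\Xi$. Thus $\overline{\deg}\,c_1g\le\deg c_1+\deg^*g$.

Next choose $h\in S$ with $C(h)\neq0$. Put $c_2=C(h)^2$ and $h_1=hC(h)^{p-2}$. Then $c_2=C(c_2h_1)$, and so
$$c_2g=C^e\big(c_2h_1^{(p^e-1)/(p-1)}g^{p^e}\big).$$
Letting $e\to\infty$ gives $\deg c_2g\le\overline{\deg}\,g+\deg h_1+\kappa$. Take $c=c_1c_2$.
\end{proof}

For divisorial $w$, let $E(w)$ be the fraction field of the graded ring of $w$, and let $\bar g$ be the initial form of $g$. If $\omega=h\omega_w$, we equip $E(w)$ with the form $\bar\omega=\bar h\dlog\bar\pi\wedge\dlog\bar y$. Expansion in the orthogonal $p$-basis shows that $C_{\bar\omega}(\bar g)$ is either $0$ or $\overline{Cg}$.

\begin{lemma}\label{lift}
Let $w$ be a divisorial extension of $v$, and let $\xi$ be a valuation on $E(w)$ which is trivial on $E(v)$ and has $A(\bar\omega;\xi)\le\kappa$. Then, for small $\eta>0$, there are valuations $w_\eta$ on $F$ extending $v$ with $A(\omega;w_\eta)\le A(\omega;w)+\eta\kappa$. For each $g\neq0$ they satisfy $w_\eta(g)=w(g)+\eta\xi(\bar g)$ once $\eta$ is small enough.
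\end{lemma}
\begin{proof}
Write the completion of $F$ as $k((\pi))$ with $y\in k$, and identify $E(w)$ with $k(\pi)$. The series $\sum c_j\pi^j$ with $w(\pi^j)+\eta\xi(c_j\pi^j)\to\infty$ form a ring. On this ring, the minimum of these numbers is a valuation $w_\eta$.

Elements of $F$ are algebraic over $k(\pi)$, so their coefficients satisfy $\xi(c_j)\ge-O(j)$ by Eisenstein's theorem. Hence $w_\eta$ is defined on $F$ for small $\eta$, and the formula for $w_\eta(g)$ holds. The Cartier operator of $\omega_w$ acts termwise on series. Thus $A(\omega_w;w_\eta)\le\eta A(\bar\omega_w;\xi)$, and we add $w_\eta(h)=w(h)+\eta\xi(\bar h)$.

Let $K'\subseteq K$ be generated by a uniformiser and lifts of a transcendence basis of the residue field. For small $\eta$, these generators differ from their initial forms by elements of larger $w_\eta$-value. As $\xi$ is trivial on $E(v)$, it follows that $w_\eta=v$ on $K'$. The finitely many extensions of $v|_{K'}$ to $K$ are distinguished by finitely many elements, so $w_\eta|_K=v$ for small $\eta$.
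\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{attain}}]
After rescaling the variables, we may assume $x_i\in\ff$. Let $D\ge1$ bound the degrees in $\ff$. By induction on $n$, we find an integer $\mathsf e\ge1$ and a number $c>0$, depending only on $n,D,L$, and a divisorial minimiser $w$ with the following properties.
\begin{enumerate}
\item[(i)] The ramification index of $w$ over $v$ divides $\mathsf e$.
\item[(ii)] Let $(S,\deg)$ be a degree function of cost $\kappa$ for $E(w)/E(v)$. If $S$ contains the initial forms of $K[x]$, and $\deg\bar f\le\kappa$ for all $f\in\ff$, then its volume is at least $c\kappa^{-n}$.
\end{enumerate}
The case $n=0$ is trivial. Let $n\ge1$, and let $\mathsf e',c'$ be the constants for $n-1$. For an extension $u$ of $v$ to $K(x_1)$, let $M(u)$ be the infimum of $\Psi$ over the extensions of $u$. If $u$ is divisorial, the induction hypothesis applies over $(K(x_1),u)$. By (\ref{lower}),
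\begin{equation}\label{coercive}
\Psi(w)\ge A(\omega_K;v)+\max\{0,-w(x_1),\dots,-w(x_n)\}.
\end{equation}
We normalise $v$ to have rational values.

\medskip\noindent\emph{Step 1. Valuations on the line.}
We recall MacLane's description \cite{Mac}; see also \cite[Chapter 4]{Rue}. Either $u$ has rational value group and algebraic residue extension, or $u=u_r$ lies on an \emph{edge} $(u_r)_{r>r_0}$. An edge is given by a monic key polynomial $\psi\in K[x_1]$ of some degree $m$, through
$$u_r\Big(\sum c_j\psi^j\Big)=\min_j\big(u(c_j)+jr\big)\qquad(\deg c_j<m).$$
The values $u(c_j)$ do not depend on $r$, and they form a group $\Gamma$ in which $v(K^\times)$ has index at most $m$. For $m=1$ we have $r_0=-\infty$. For $m>1$, the valuation $u_{r_0}$ is divisorial and lies on an edge of smaller degree.

If $r>r_0$ is irrational, then $u_r$ is the only extension of $v$ taking the value $r$ on $\psi$. If $r>r_0$ is rational, then $u_r$ is divisorial and $E(u_r)=E_\psi(\bar\psi)$. Here $\bar\psi$ is transcendental, and $E_\psi$ is the extension of $E(v)$ of degree $m$ spanned by the initial forms of the $c_j$.

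Write $M(r)=M(u_r)$. This function is lower semicontinuous for $r\ge r_0$. Indeed, by (\ref{coercive}) and Tychonoff's theorem, valuations with bounded $\Psi$ have limit points among the semivaluations on $K[x]$. Inequality (\ref{cart}) passes to the limit, and it forces the kernel to vanish.

\medskip\noindent\emph{Step 2. Moving a valuation.}
We use two filtered rings $R$. The first is $K[x]$ with the total degree. The second is $K[x,\psi^{-1}]$, where $\deg g$ is the least integer $k\ge0$ such that $\psi^kg$ is a polynomial of total degree at most $2mk$. In both cases $p\deg Cg\le\deg g+p-1$, and $\deg f\le D$ for $f\in\ff$.

Let $\Psi(w)<\infty$. For $\eta\ge0$ put
$$\nu_\eta(g)=\sup\Big\{\min_i\big(w(g_i)-\eta\deg g_i\big):g=\sum g_i\Big\}.$$
Then $w-\eta\deg\le\nu_\eta\le w$, and $\nu_\eta$ satisfies the hypotheses of Lemma~\ref{perron} with $a=A(\omega;w)+\eta$. So each $0\neq g\in R$ yields a valuation $w'$ extending $v$ with
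\begin{equation}\label{move}
w'(g)=\bar\nu_\eta(g),\qquad\Psi(w')\le\Psi(w)+\eta L_0,\qquad L_0=1+LD.
\end{equation}
In the supremum we may assume $\deg g_i\le\deg g$, by merging the summands of larger degree. Hence $\bar\nu_\eta(g)$ is continuous in $\eta$.

\medskip\noindent\emph{Step 3. Reduction to divisorial $u$.}
Suppose that $u=w|_{K(x_1)}$ is not divisorial, and take $R=K[x]$. We claim that for every $\eta>0$ some $g\in K[x_1]$ has $\bar\nu_\eta(g)<w(g)$, and that $g=\psi$ will do if $u$ lies on an edge.

The extension of $w$ to polynomials over the completion of $K$ still satisfies (\ref{cart}), so it has no kernel. Therefore the polynomials of degree at most $k$ have a $w$-orthogonal basis $(h_l)$. Let $P\in\overline K{}^n$ satisfy $v(h_l(P))\ge w(h_l)-1$ for all $l$. Then $v(h(P))\ge w(h)-1$ whenever $\deg h\le k$.

Let $\deg g\ge k$, and let $q$ be the least power of $p$ with $qk\ge\deg g$. Expand $g=\sum_bb\,g_b^q$ in the monomials $b$ with exponents less than $q$ in a $p$-basis of $K$ and in $x$. Then $\deg g_b\le k$. Let $A_1$ be the log discrepancy at $w$ of the logarithmic form of this $p$-basis of $F$; it is finite and nonnegative. Iterating (\ref{cart}) gives $w(bg_b^q)\ge w(g)-qA_1$. Hence
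$$v(g(P))\ge w(g)-q(A_1+n+1)\ge w(g)-\eta\deg g,$$
provided that $k\ge p(A_1+n+1)/\eta$. Taking powers extends the outer inequality to all $g$, and so $\bar\nu_\eta(g)\le v(g(P))$.

Such points $P$ exist by quantifier elimination in algebraically closed valued fields, since the generic point satisfies the conditions with suitable rational bounds. Suppose that $u=u_r$ with $r$ irrational. The values of $\psi$ allowed by these conditions form a finite union of intervals with rational or infinite endpoints, and $r$ is among them. So we can arrange $v(\psi(P))<r$. In the remaining case, every nonzero initial form is invertible in the graded ring of $K[x_1]$. Then $v(g(P))\ge u(g)$ for all $g\in K[x_1]$ would imply equality for all $g$, which fails for the minimal polynomial of $x_1(P)$. The claim follows.

By (\ref{move}) and continuity in $\eta$, an arbitrarily small increase of $\Psi$ makes $w(g)$ irrational for some $g\in K[x_1]$. Then $u=u_r$ with $r$ irrational. For such $r$, the same argument with $g=\psi$ bounds $M$ at all irrational points slightly to the left of $r$. By semicontinuity,
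\begin{equation}\label{irr}
M(r)\ge\limsup_{r'\uparrow r,\ r'\text{ rational}}M(r').
\end{equation}
So $\inf\Psi$ is the infimum of $M(u)$ over the divisorial $u$.

\medskip\noindent\emph{Step 4. A volume inequality.}
Let $u=u_r$ with $r>r_0$ rational, and let $w$ be the minimiser over $u$ provided by induction. Let $(S,\deg)$ satisfy the hypotheses of (ii). Suppose that $z\in\{\bar\psi,\bar\psi^{-1}\}$ lies in $S$, and that $\deg^*z\le\beta$ with $\beta>0$. We claim that
\begin{equation}\label{volineq}
\vol(\deg)\ge\frac{c'm}{2^n\beta(\kappa+\beta)^{n-1}}.
\end{equation}
Put $S_k=\{\deg^*\le k\}$. The field $E_\psi$ is algebraic over $E(v)$, so it lies in $S_0$. On the ring $E(u)S$ define $\deg'g=\inf\{k:g\in E(u)S_k\}$. Since
$$E(u)=\sum\nolimits_{j<p}E(u)^pE_\psi z^j,$$
this is a degree function of cost $\kappa+\beta$ for $E(w)/E(u)$.

By induction, $S_{k+1}$ contains at least $(c'-o(1))(k/(\kappa+\beta))^{n-1}$ elements which are independent over $E(u)$. Multiply them by a basis of $E_\psi/E(v)$ and by the powers $z^j$ with $0\le j\le k/\beta$. The products lie in $S_{2k+1}$ and are independent over $E(v)$. Now Lemma~\ref{star} gives (\ref{volineq}).

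\medskip\noindent\emph{Step 5. The shape of $M$ on an edge.}
Keep $u$ and $w$. Take $y=\psi$ in the first ring of Step 2, or $y=\psi^{-1}$ in the second. Filter the $E(v)$-span of the initial forms of $R$ by the spans of the $\bar g$ with $\deg g\le k$. This defines a degree function of cost $D$ as in (ii). Its volume is at most $1$ in the first case, and at most $(2m)^n$ in the second.

Put $\beta=\lim(\deg\bar y^k)/k\ge\deg^*\bar y$. By (\ref{volineq}), we have $\beta\ge\beta_+(m)$ in the first case and $\beta\ge\beta_-(m)$ in the second. These bounds are positive and depend only on $m,n,D,L$. Moreover, $\beta_+(m)\to\infty$ as $m\to\infty$.

If $g=\sum g_i$, then the sum of those $g_i$ with $w(g_i)\le w(g)$ has initial form $\bar g$. Hence $\nu_\eta(g)\le w(g)-\eta\deg\bar g$, and so $\bar\nu_\eta(y)\le w(y)-\eta\beta$. Now (\ref{move}) gives, for irrational $r'$ and then by semicontinuity for all $r'\ge r_0$,
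\begin{equation}\label{lip}
M(r')\le M(r)+\frac{L_0}{\beta_+(m)}(r-r')\quad(r'<r),\qquad
M(r')\le M(r)+\frac{L_0}{\beta_-(m)}(r'-r)\quad(r'>r).
\end{equation}

Rescale so that $\Gamma=\ZZ$; this does not change slopes. By (i), the number $\mathsf e'j\,M(i/j)$ is an integer for every reduced fraction $i/j>r_0$. Consider a Farey sequence of large order. The slope of $\mathsf e'M$ between two consecutive terms is then an integer, and it is bounded by (\ref{lip}). At a term $i/j$, the two adjacent slopes differ by a multiple of $j$, because $j$ divides the sum of the neighbouring denominators. So they agree if $j$ is large in terms of $m,n,D,L$.

Consequently, on the rational $r>r_0$ the function $M$ is piecewise affine. Its slopes lie in $\ZZ/\mathsf e'$, and its breaks lie in a grid $\Gamma/j(m)$, where $j(m)$ depends only on $m,n,D,L$.

Choose $m_0$ such that $\beta_+(m)>\mathsf e'L_0$ for $m>m_0$. On an edge of degree $m>m_0$, all slopes are then nonnegative. Also, (\ref{lip}) shows $M(r_0)\le\lim_{r\downarrow r_0}M(r)$ for every $m>1$. For $m=1$, we have $M(r)\to\infty$ as $r\to-\infty$ by (\ref{coercive}).

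\medskip\noindent\emph{Step 6. Conclusion.}
By Step 5 and induction on $m$, the infimum of $M$ equals its infimum over the grid points of the edges with $m\le m_0$. The ramification indices of these points divide a fixed integer. So the values of $M$ at these points lie in a discrete subgroup of $\RR$. They are bounded below, so the minimum is attained.

Among the edges carrying a divisorial minimiser, choose one of least degree $m$. Then $u_{r_0}$ is not a minimiser, so $m\le m_0$. There is a least rational $r$ for which $u_r$ is a minimiser, and it is a grid point. Let $w$ be the minimiser over $u_r$ provided by induction. It satisfies (i). By the choice of $r$ and by (\ref{irr}), all real $r'$ slightly smaller than $r$ satisfy
\begin{equation}\label{strict}
M(r')\ge M(r)+(r-r')/\mathsf e'.
\end{equation}

To prove (ii), let $\xi\in\Xi$ with $\xi(\bar\psi)<0$. Lemma~\ref{lift} gives
$$\Psi(w_\eta)\le\Psi(w)+\eta\kappa(1+L),\qquad w_\eta(\psi)=r+\eta\xi(\bar\psi).$$
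Choose a small $\eta$ for which the last value is irrational, so that $w_\eta$ lies over the edge. Then (\ref{strict}) yields $-\xi(\bar\psi)\le\mathsf e'(1+L)\kappa$. Hence $\deg^*\bar\psi\le\mathsf e'(1+L)\kappa$, and (ii) follows from (\ref{volineq}).
\end{proof}

\end{document}
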